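\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\proj{\mathbb P}
\def\E{\mathop{\mathbb E}}
\def\Prob{\mathop{\mathrm{Prob}}}
\def\Hd{\mathcal H_{\mathbf d}}
\def\Dn{\mathcal D}
\def\cB{\mathcal B}
\def\Oh{\mathcal O}
\def\tO{\widetilde{\mathcal O}}
\def\dpr{d_{\proj}}
\def\mun{\mu_{\rm norm}}
\def\De{\mathrm D}
\def\Id{\mathrm I}
\def\e{\varepsilon}
\def\s{\sigma}
\def\z{\zeta}
\def\oU{\overline U}
\def\ATH{\textsf{ATH}}
\def\BH{\textsf{BH}}

\begin{document}

\title{Smale's 17th Problem in Quasi-linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smale's 17th problem asks for a deterministic algorithm that finds an approximate zero of $n$ complex polynomials in $n$ unknowns in average time polynomial in the input size $N$. B\"urgisser and Cucker reached $N^{\Oh(\log\log N)}$, and Lairez settled the problem with a bound that is at least quadratic in $N$. We give a deterministic algorithm of average cost $N(\log N)^{\Oh(1)}$, uniformly in $n$ and in the degrees $d_i\ge2$. Its smoothed cost is $N(\log(N/\s))^{\Oh(1)}$, where the previous bound was linear in $1/\s$. Both estimates follow from a worst-case result: for \emph{every} system, a randomized algorithm finds a point with residual at most $\e$ in $N(\log(N/\e))^{\Oh(1)}$ operations. Operations have unit cost, as in Smale's formulation. If arithmetic on long integers is not exploited, the bounds grow by a factor $n$. The main tool is a homotopy method whose number of steps is governed by the branch points of an algebraic curve and depends only logarithmically on condition numbers.
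\end{abstract}

\maketitle

\section{Introduction}

The 17th problem on Smale's list~\cite{Sm} concerns a square system of complex polynomial equations drawn at random. It asks whether one zero can be approximated by a uniform algorithm in average polynomial time. We first review what is known and describe our contribution. For this purpose, let $\Hd$ be the space of systems of $n$ homogeneous polynomials of degrees $d_1,\dots,d_n$ in $n+1$ variables, let $N=\dim_\C\Hd$, and let $D=\max_id_i$. Full definitions are in Section~\ref{s:prelim}.

The approach set up by Shub and Smale~\cite{SS5} joins the input $f$ by a segment to a system with a known zero, and follows that zero with Newton's method. Beltr\'an and Pardo~\cite{BP} showed how to draw a good starting pair at random. B\"urgisser and Cucker~\cite{BC} proved that the resulting algorithm has smoothed cost $\Oh(nD^{3/2}N^2/\s)$ under perturbations of size $\s$, and expected cost $\Oh(nD^3N^2\mu_{\max}^2(f))$ on a fixed input. Their main theorem is a deterministic algorithm of average cost $N^{\Oh(\log\log N)}$.

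Lairez~\cite{L1} then solved the problem, with average cost $\Oh(nD^{3/2}N^2)$, by using the trailing digits of the input as a source of randomness. For randomized algorithms the average cost was lowered to $\Oh(nD^{3/2}N^{3/2})$ in~\cite{ABBCS}, and to $\Oh(n^6D^4N)$ by Lairez's rigid paths~\cite{L2}. The last bound is $N^{1+o(1)}$ when $n$ and $D$ both tend to infinity, but not when one of them is bounded. For quadrics, the best of these bounds is $N^{11/6}$. Rigid paths were extended to systems given by evaluation programs in~\cite{BCL}, for inputs subjected to random unitary changes of variables.

In all these results the cost is polynomial in a condition number. Paths along which the dependence is logarithmic do exist~\cite{BS}, but their construction uses the zero that one is looking for.

Our first goal is to obtain a logarithmic dependence along ordinary segments. We expand the path in a Taylor series whose order is proportional to the logarithm of the condition number. A step can then be as long as the complex geometry of the path allows. The segment lies in a pencil, and the zeros of the systems in this pencil form a curve with $d_1\cdots d_n$ sheets. For equal degrees this curve has only $\Oh(n^2)$ branch points \emph{per sheet}, whatever $f$ is. We deduce that a random sheet is traversed in about $n$ steps.

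The second goal is a worst-case analysis. We find a point with residual $\e$, for any input, in time quasi-linear in $N$ and polynomial in $\log(1/\e)$. A condition-based bound polynomial in $\log\mu_{\max}(f)$ follows.

The third goal is Smale's problem itself. Theorem~\ref{t:main} gives a deterministic algorithm with average cost $N(\log N)^{\Oh(1)}$ and smoothed cost $N(\log(N/\s))^{\Oh(1)}$, for all $n$ and all degrees $d_i\ge 2$. Since reading the input takes $N$ steps, this is optimal up to the logarithmic factor.

Finally, we return to the total-degree homotopy, for which~\cite{BC} obtained a bound exponential in $D$. With our step rule it has polynomial average cost. This solves Smale's problem without extracting random bits from the input. With a random phase and a random starting zero, the same homotopy handles every system given by a straight-line program in polynomial time.

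Two limitations should be stated. We do not reach $\Oh(N)$, and we have not optimized the power of the logarithm. Also, when $n\ge D$ we save a factor $n$ by packing many short integers into one long one. This is legitimate in Smale's model but does not reduce bit complexity. Without it our average cost is $nN(\log N)^{\Oh(1)}$, which is $N^{4/3+o(1)}$ at worst and still improves on the bounds above.

Several ingredients are borrowed. High-order predictors are used in practical and certified path trackers~\cite{vdH,TVV,Ti}. For one polynomial in one variable, step lengths were related to critical values in~\cite{SS1,KMS}. The random phase is the ``gamma trick'' of~\cite{MS}, and introducing the equations in groups is a form of regeneration~\cite{HSW}. Our sampling lemma adapts~\cite{BP}, and a related linearization appears in~\cite{L2}. The Gaussian estimates come from~\cite{BC}, the use of trailing digits from~\cite{L1}, and the packing is known as binary segmentation~\cite{Pan}. We also use Heinz's rescaling argument and the length--area method, both classical.

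\section{Preliminaries}\label{s:prelim}

\subsection{Setting and Notation}

The space $\Hd$ carries the Bombieri--Weyl inner product, and $S(\Hd)$ is its unit sphere. We put $\Dn=d_1\cdots d_n$. Systems outside the discriminant variety $\Sigma$ have $\Dn$ zeros in $\proj^n$, all simple. Points of $\proj^n$ are represented by unit vectors unless we say otherwise, and $\cos\dpr(x,y)=|\langle x,y\rangle|$.

From \S\ref{ss:worst} on, the input system has all degrees $d_i\ge2$, so that
\begin{equation}\label{e:N}
N\ge\max\{n^3/2,\ nD,\ 2^{\min(n,D)}\}.
\end{equation}
Auxiliary systems may contain linear equations.

A form $q_i$ is the restriction to the diagonal of a symmetric multilinear form of Frobenius norm $\|q_i\|$. Hence $\|q(y)\|\le\|q\|$ for unit $y$, and
\begin{equation}\label{e:der}
\|\De^kq(y)\|\le3D^k\|q\|\qquad(k=0,1,2,\quad\|y\|\le1+1/D).
\end{equation}

The \emph{cost} of a computation is the number of arithmetic operations, comparisons and square roots performed on real numbers. Randomized algorithms may also toss fair coins. A number of modulus at most $2^b$ can be rounded to $b$ binary places at cost $\Oh(b)$. All implied constants, and the exponents called $c$, are absolute.

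\subsection{Condition Numbers}

For a simple zero $\z$ of $q$ let
\[
\mun(q,\z)=\|q\|\,\|\De q(\z)^\dagger\,\mathrm{diag}(\sqrt{d_i})\|\ge1.
\]
For $q\notin\Sigma$, let $\mu_2(q)$ be the quadratic mean and $\mu_{\max}(q)$ the maximum of these numbers over the zeros of $q$. A point $x$ is an \emph{approximate zero} of $q$ if its projective Newton iterates $x_k$ satisfy $\dpr(x_k,\z)\le2^{1-2^k}\dpr(x,\z)$ for some zero $\z$. By the $\gamma$-Theorem~\cite[Thm.~2.2]{BC}, this holds whenever
\begin{equation}\label{e:gamma}
\dpr(x,\z)\le\big(3D^{3/2}\mun(q,\z)\big)^{-1}.
\end{equation}

We mostly use an unnormalized condition number. Let $A(q,x)$ be the square matrix obtained by appending the row $x^*$ to $\De q(x)$, and put $\kappa(q,x)=\|A(q,x)^{-1}\|$. At a simple zero, $\kappa(q,\z)=\max\{1,\|\De q(\z)^\dagger\|\}$. In particular, $\kappa\le\mun\le\sqrt D\,\kappa$ at such a zero if $\|q\|=1$.

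\subsection{Gaussian Distributions}

We write $N(\bar q,\s^2\Id)$ for the Gaussian on $\Hd\simeq\mathbb R^{2N}$ with mean $\bar q$ and variance $\s^2$ in each real coordinate. A \emph{random zero} of $q\notin\Sigma$ is one chosen uniformly among its $\Dn$ zeros.

\begin{proposition}[B\"urgisser--Cucker]\label{p:BC}
Let $q\sim N(\bar q,\s^2\Id)$ and let $\z$ be a random zero of $q$. Then, for $T>0$,
\[
\E\frac{\mu_2^2(q)}{\|q\|^2}\le\frac{e(n+1)}{2\s^2},\qquad
\Prob\Big\{\frac{\mun(q,\z)}{\|q\|}\ge T\Big\}\le\frac{e^2(n+1)^2}{16\s^4T^4}.
\]
\end{proposition}

The first bound is~\cite[Thm.~3.6]{BC}. The second is~\cite[Lemma~7.4]{BC} applied to the conditional density found in~\cite[Lemma~8.10]{BC}. It gives
\begin{equation}\label{e:tail}
\Prob\{\kappa(q,\z)\ge T\}\le2n^2(\s T)^{-4}\qquad(T>1).
\end{equation}
This remains true if the equations are independent isotropic Gaussians with different variances, all at least $\s^2$. Indeed, one can split off the excess variance as an independent summand and condition on it.

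\section{Statement of Main Results}

\subsection{The Homotopy Continuation Routine \ATH}

Let $f,g\in\Hd$ and $q_\tau=(1-\tau)g+\tau f$. A \emph{lifting} is a continuous family $\z_\tau$ of simple zeros of $q_\tau$. Let $M\ge100\max(n,D)$ be a power of two. We call a lifting \emph{$M$-regular} on $[0,\tau_1]$ if $\|f\|,\|g\|\le M$ and $\kappa(q_\tau,\z_\tau)\le M$ on this interval. Put
\[
\theta=\frac1{8\sqrt D},\qquad p=10\log_2M,\qquad\eta=M^{-9p}.
\]
Let $\rho(\tau)$ be the supremum of the $r\le1$ such that the lifting extends to a holomorphic family of zeros of $q_{\tau+s}$ on the complex disc $|s|<r$, staying within distance $\theta$ of $\z_\tau$.

Algorithm \ATH\ (Adaptive Taylor Homotopy) receives $f,g,M,\tau_1$ and a vector $x$. It starts with $\tau=0$ and repeats the following until $\tau=\tau_1$.
\begin{enumerate}
\item Find $y(s)=x+y_1s+\dots+y_ps^p$ such that the coefficients of $s,\dots,s^p$ in $\big(q_{\tau+s}(y(s)),\langle y(s)-x,x\rangle\big)$ have norm at most $\eta$.
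\item Let $h$ be the largest of $\frac14,\frac18,\dots$ with $(4h)^j\|y_j\|\le D^{-1/2}$ for all $j$. If $h>\tau_1-\tau$, replace $h$ by $\tau_1-\tau$.
\item Replace $\tau$ by $\tau+h$. Obtain the new $x$ from $y(h)$ by Newton's iteration with a frozen Jacobian, as specified in Section~\ref{s:ATH}.
\end{enumerate}

\begin{theorem}\label{t:ATH}
Suppose that the lifting is $M$-regular on $[0,\tau_1]$ and that $x$ is within $\eta$ of a unit representative of $\z_0$. Then $\rho\ge M^{-8}$ on $[0,\tau_1]$, and \ATH\ stops after at most
\[
1+9\int_0^{\tau_1}\frac{d\tau}{\rho(\tau)}
\]
iterations, with $x$ within $\eta$ of a unit representative of $\z_{\tau_1}$.

An iteration consists of $(\log M)^{\Oh(1)}$ tasks of three kinds: evaluating $\De f$ and $\De g$ at a power series truncated at order $p$, solving a linear system of order $n+1$, and performing $n$ scalar operations. It suffices to know $f$ and $g$ to within $M^{-20p}$ and to store vectors with $\Oh(\log^2M)$ bits per entry.
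\end{theorem}

\subsection{The Main Technical Result}

The next statement involves no condition number and no assumption on the size or the zeros of $f$.

\begin{theorem}\label{t:branch}
Let $g\in\Hd\setminus\Sigma$ and $f\in\Hd$. Let $I$ be a nonempty set of indices with $f_i=g_i$ for $i\notin I$, and put
\[
B=\Big(\sum_{j=1}^nd_j\Big)\Big(\sum_{i\in I}\frac1{d_i}\Big).
\]
Multiply the equations $g_i$, $i\in I$, by a common uniformly random phase $e^{\mathrm i\varphi}$, and let $\z_0$ be an independent random zero of $g$. Almost surely the lifting exists on $[0,1)$, and for $\Lambda\ge1$ the integral
\[
X_\Lambda=\int_{|\log\frac\tau{1-\tau}|\le\Lambda}\frac{d\tau}{\rho(\tau)}
\quad\text{satisfies}\quad
\big(\E X_\Lambda^{3/2}\big)^{2/3}=\Oh\big(\Lambda+\sqrt{B\Lambda}\,\big).
\]
\end{theorem}

For $\Lambda=8\log M$, the part of $[0,1]$ left out of this integral has length at most $2M^{-8}$. So, on an $M$-regular lifting, the number of iterations of \ATH\ is at most
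\begin{equation}\label{e:K}
19+9X_{8\log M}.
\end{equation}

\subsection{Worst-case and Condition-based Analysis}\label{ss:worst}

\begin{theorem}\label{t:worst}
There is a randomized algorithm \BH\ that, for every $f\in S(\Hd)$ and $0<\e\le\frac12$, stops after $\Oh(N\log^c(N/\e))$ operations with a unit vector $x$ having the following property. Jointly with the coin tosses one can define a system $\tilde f$ and a random zero $\z$ of $\tilde f$ such that, with probability at least $3/4$,
\[
\|\tilde f-f\|\le\e\quad\text{and}\quad\dpr(x,\z)\le\e.
\]
\end{theorem}

In that event $\|f(x)\|\le4D\e$ by~\eqref{e:der}. Running \BH\ with $\e/(4D)$ therefore gives residual at most $\e$ within the same cost bound.

\begin{corollary}\label{c:cond}
There is a Las Vegas algorithm that computes an approximate zero of any $f\in\Hd\setminus\Sigma$ with expected cost $\Oh\big(N\log^c(N\mu_2(f))\big)$.
\end{corollary}

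\subsection{A Quasi-linear Solution of Smale's 17th Problem}

\begin{theorem}\label{t:main}
There is a deterministic algorithm whose output, whenever it halts, is an approximate zero of its input $f\in\Hd$. Its cost $\mathsf{time}(f)$ is invariant under scaling of $f$, and for $0<\s\le1$,
\[
\sup_{\|\bar f\|\le1}\ \E_{f\sim N(\bar f,\s^2\Id)}\mathsf{time}(f)=\Oh\big(N\log^c(N/\s)\big).
\]
In particular, its average cost on $S(\Hd)$ is $\Oh(N\log^cN)$.
\end{theorem}

\begin{remark}
If the packing of \S\ref{ss:pack} is omitted, the last three statements hold with the bounds multiplied by $n$.
\end{remark}

\subsection{The Total-degree Homotopy}

Let $\oU_i=(X_0^{d_i}-X_i^{d_i})/\sqrt{2n}$. This is the start system of Algorithm \textsf{MD} in~\cite{BC}.

\begin{theorem}\label{t:total}
\begin{enumerate}
\item Let $f$, with $\|f\|\le1$, be given by a division-free straight-line program of length $L$, and let $0<\e\le\frac12$. Starting from a random zero of $e^{\mathrm i\varphi}\oU$, with $\varphi$ uniform, \ATH\ finds with probability at least $1/2$ a unit vector $x$ with $\|f(x)\|\le\e$, at cost $L\,(nD\log(2/\e))^{\Oh(1)}$.
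\item There is a deterministic algorithm that only follows the segment from $\oU$ to $f$, starting at $(1:\dots:1)$, and that computes an approximate zero of $f\sim N(0,\Id)$ with average cost $N^{\Oh(1)}$.
\end{enumerate}
\end{theorem}

\section{Complexity Analysis of \ATH}\label{s:ATH}

We need a quantitative inverse function theorem. The exponents in it are deliberately generous.

\begin{lemma}\label{l:pert}
Let $M\ge100\max(n,D)$ be real, $\|z\|=1$, $\|q\|\le M$ and $\kappa(q,z)\le M$. Let $\cB$ be the closed ball of radius $M^{-4}$ about $z$. For $x\in\cB$ and $\|\tilde q-q\|\le M^{-4}$ put $\Psi(y)=(\tilde q(y),\langle y-x,x\rangle)$.
\begin{enumerate}
\item On $\cB$ we have $\|\De\Psi(y)-A(q,z)\|\le\frac1{100M}$, $\|\De\Psi(y)^{-1}\|\le2M$, and $\|y-y'\|\le2M\|\Psi(y)-\Psi(y')\|$.
\item If $\|\Psi(z)-v\|\le\frac12M^{-5}$, then $\Psi(y)=v$ has a unique solution in $\cB$. It depends holomorphically on $(\tilde q,v)$.
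\item If $\gamma:=\|q(z)\|+\|\tilde q-q\|\le M^{-6}$, then $\tilde q$ has exactly one zero $\z$ with $\tan\dpr(\z,z)\le M^{-4}$. It satisfies $\dpr(\z,z)\le2M\gamma$ and $\kappa(\tilde q,\z)\le2M$.
\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{e:der}, the first norm in (1) is at most $(3D+3D^2M+1)M^{-4}\le\frac1{100M}$. The other two bounds follow. For (2), the map $y\mapsto y-A(q,z)^{-1}(\Psi(y)-v)$ contracts $\cB$ by the factor $1/100$ and moves $z$ by at most $M^{-4}/2$. For (3), apply (1) and (2) with $x=z$ and $v=0$. The bound on $\kappa$ is (1) with $x=y=\z$, since $\De\Psi(x)=A(\tilde q,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ATH}]
Consider an iteration that begins with $x$ within $\eta$ of a unit representative $z$ of $\z_\tau$. Write $\Psi_s(y)=(q_{\tau+s}(y),\langle y-x,x\rangle)$, and note that $\|q_{\tau+s}-q_\tau\|\le2M|s|$.

\smallskip\noindent\textbf{(a) The Taylor coefficients.}
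For $|s|\le M^{-8}$, Lemma~\ref{l:pert} gives a holomorphic representative $z(s)=z+\sum_jz_js^j\in\cB$ of $\z_{\tau+s}$ with $\langle z(s),z\rangle=1$. Since $M^{-4}\le\theta$, we get $\rho(\tau)\ge M^{-8}$. Moreover $\|\Psi_s(z(s))\|\le3\eta$.

Let $r(s)$ be the part of degree at most $p$ of $\Psi_s(y(s))$. Its constant term has norm at most $3DM\eta$, so $\|r(s)\|\le M^2\eta$ for $|s|\le1$. By Lemma~\ref{l:pert}(2), the equation $\Psi_s(\tilde y(s))=r(s)$ has a holomorphic solution $\tilde y(s)\in\cB$ on $|s|\le M^{-8}$, with $\tilde y(0)=x$. As $\De\Psi_0(x)$ is invertible, $y(s)$ is the Taylor polynomial of $\tilde y(s)$. Lemma~\ref{l:pert}(1) gives $\|\tilde y(s)-z(s)\|\le M^4\eta$. By Cauchy's inequalities, for $1\le j\le p$,
\begin{equation}\label{e:coef}
\|y_j\|\le M^{8j},\qquad\|y_j-z_j\|\le M^{8p+4}\eta\le\frac1{2\sqrt D}.
\end{equation}

\smallskip\noindent\textbf{(b) The step is long.}
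Suppose that $h$ is not truncated, and let $\tau'\in[\tau,\tau+h]$. We claim that $\rho(\tau')\le9h$. This is clear if $h=1/4$. Otherwise, assume $\rho(\tau')>9h$. The lifting then extends to the disc $|s|\le8h$ about $\tau$ and stays within $2\theta$ of $\z_\tau$. On this disc $\|z(s)-z\|\le\tan2\theta\le1/(2\sqrt D)$. Cauchy's inequalities, \eqref{e:coef} and $8h\le1$ yield $(8h)^j\|y_j\|\le D^{-1/2}$ for all $j$. This contradicts the maximality of $h$.

Thus every iteration but the last contributes at least $1/9$ to $\int d\tau/\rho$.

\smallskip\noindent\textbf{(c) The step stays on the path.}
For $|s|\le2h$ we have $\|y(s)-x\|\le D^{-1/2}$ and $|\langle y(s)-x,x\rangle|\le\eta$. Hence
\[
1-\frac1{2D}\le\|y(s)\|\le1+\frac1D,
\]
and $\|q_{\tau+s}(y(s))\|\le6M$ by~\eqref{e:der}. We bound the coefficients of order greater than $p$ by Cauchy's inequalities on this disc. For $|s|\le h$ this gives
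\[
\|q_{\tau+s}(y(s))\|\le M^2\eta+6M\,2^{-p}\le7M^{-9}.
\]
So the unit vector $\hat y(s)=y(s)/\|y(s)\|$ has residual at most $M^{-8}$.

For real $s\in[0,h]$ let $\alpha(s)=\dpr(\hat y(s),\z_{\tau+s})$, and suppose $\alpha(s)\le M^{-5}$. Apply Lemma~\ref{l:pert}(1) at $(q_{\tau+s},\z_{\tau+s})$ to the multiple of $\hat y(s)$ whose inner product with $\z_{\tau+s}$ is $1$. It gives $\tan\alpha(s)\le4M^{-7}\le M^{-6}$. Since $\alpha$ is continuous and $\alpha(0)\le2\eta$, it follows that $\alpha(h)\le M^{-6}$.

\smallskip\noindent\textbf{(d) The corrector.}
Round $\hat y(h)$ to a vector $w$ within $2M^{-6}$ of a unit representative $z'$ of $\z_{\tau+h}$. Put $\Psi(y)=(q_{\tau+h}(y),\langle y-w,w\rangle)$. By Lemma~\ref{l:pert}, $\Psi$ has a zero within $6M^{-5}$ of $z'$, and this zero represents $\z_{\tau+h}$. By the same lemma, the map
\[
y\mapsto y-A(q_{\tau+h},w)^{-1}\Psi(y)
\]
has Lipschitz constant at most $1/25$ on the ball $\cB$ about $z'$. Iterate it $\Oh(b)$ times from $w$, with errors at most $2^{-b}$, and normalize. The result is within $\Oh(2^{-b})$ of a unit representative of $\z_{\tau+h}$. For this, $q_{\tau+h}$ need only be known to within $2^{-b}M^{-2}$. Taking $2^{-b}=\eta/M$ restores the hypothesis for the next iteration.

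\smallskip\noindent\textbf{(e) Cost and precision.}
Let $c_j$ be the coefficient of $s^j$ in $\Psi_s(x+\dots+y_{j-1}s^{j-1})$. In step~(1) we take for $y_j$ an approximation of $-A(q_\tau,x)^{-1}c_j$ to within $\eta M^{-3}$. Values of $f$ and $g$ are obtained from $\De f$ and $\De g$ by Euler's identity.

The argument in (a) applies at every order up to $p$, so the first bound in~\eqref{e:coef} holds throughout the recursion. By Cauchy's inequalities on $|s|=M^{-9}$, an error $\delta$ in $f$ and $g$ changes $c_j$ and $A(q_\tau,x)y_j$ by at most $M^{9p+1}\delta$. Hence $\delta=M^{-20p}$ is enough. All stored vectors have norm $M^{\Oh(p)}$ and are needed to accuracy $M^{-\Oh(p)}$. Finally, step~(2) tries $\Oh(\log M)$ values of $h$, by (a) and (b).
\end{proof}

\section{Counting Branch Points}\label{s:branch}

This section proves Theorem~\ref{t:branch}.

\subsection{The Curve of a Pencil}

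Let $b_i=f_i$ for $i\in I$ and $b_i=0$ otherwise, and put $g_t=g+tb$, with $g$ taken before multiplication by the phase. For complex $\tau\ne1$, the system $q_\tau$ has the same zeros as $g_t$, where
\begin{equation}\label{e:t}
t=e^{-\mathrm i\varphi}\frac\tau{1-\tau}.
\end{equation}
As $g\notin\Sigma$, only finitely many $g_t$ lie in $\Sigma$. So for all but finitely many $\varphi$ the liftings exist on $[0,1)$, and they match the zeros of $g$ bijectively with those of each $q_\tau$.

Let $\Gamma^\circ$ be the set of pairs $(t,\z)$ with $t\in\C$ and $\z$ a simple zero of $g_t$. It is a smooth curve on which $t$ is a local coordinate. Let $\Gamma$ be the normalization of its closure in $\proj^1\times\proj^n$. This is a compact Riemann surface, possibly disconnected. The map $t\colon\Gamma\to\proj^1$ has degree $\Dn$ and is nonconstant on every component.

Let $\delta$ be the degree of the map $\z\colon\Gamma\to\proj^n$. A generic hyperplane cuts out $\delta$ points of $\Gamma^\circ$. They are isolated solutions of $n$ equations on $\proj^1\times\proj^{n-1}$, of bidegree $(1,d_i)$ for $i\in I$ and $(0,d_i)$ otherwise. By the two-homogeneous B\'ezout theorem~\cite{MS},
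\begin{equation}\label{e:delta}
\delta\le\Dn\sum_{i\in I}\frac1{d_i}.
\end{equation}
The Fubini--Study area of $\z(\Gamma)$, counted with multiplicity, is $\pi\delta$.

Let $S$ be the finite set of points of $\Gamma\setminus\Gamma^\circ$ at which $t$ is finite. For $Q\in S$, let $\nu_Q$ be the local degree of $t$ at $Q$.

\begin{lemma}\label{l:ram}
We have $\sum_{Q\in S}\nu_Q\le14\,\Dn B$.
\end{lemma}

\begin{proof}
Put $a=\sum_j(d_j-1)$. For a generic linear form $u$ consider the meromorphic function
\begin{equation}\label{e:Delta}
\Delta=u(\z)^{-a}\det\begin{pmatrix}\De g_t(\z)\\u\end{pmatrix}
\end{equation}
on $\Gamma$. For a unit representative $\z$,
\begin{equation}\label{e:absDelta}
|\Delta|=|u(\z)|^{1-a}\,\big|\det\De g_t(\z)|_{\z^\perp}\big|.
\end{equation}
So $\Delta$ vanishes identically on no component. Its poles lie where $u(\z)=0$ or $t=\infty$, and by~\eqref{e:delta} their total order is at most $a\delta+|I|\Dn\le2\Dn B$. The same bound holds for its zeros.

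Let $P\in\Gamma^\circ$ tend to $Q\in S$. Then $M:=\kappa(g_{t(P)},\z(P))$ tends to infinity. By Lemma~\ref{l:pert}(3), the branch through $P$ extends within $\Gamma^\circ$ over the disc $|t-t(P)|\le M^{-7}$. On the other hand, the segment from $t(P)$ to $t(Q)$ lifts to a path from $P$ to $Q$. Hence $|t(P)-t(Q)|>M^{-7}$.

The singular values of $\De g_t(\z)$ are bounded near $Q$, and $u(\z(Q))\ne0$. So~\eqref{e:absDelta} gives
\[
|\Delta(P)|=\Oh(1/M)=\Oh\big(|t(P)-t(Q)|^{1/7}\big).
\]
Therefore $\Delta$ vanishes at $Q$ to order at least $\nu_Q/7$.
\end{proof}

\subsection{Discs of Small Area}

\begin{lemma}\label{l:heinz}
Let $\xi$ be a holomorphic map from the closed disc $|s|\le2r$ to $\proj^n$ with $\int\|\xi'\|^2<\pi\theta^2/8$. Then $\dpr(\xi(s),\xi(0))\le\theta$ for $|s|\le r$.
\end{lemma}

\begin{proof}
Let $K$ be the maximum of $(2r-|s|)\|\xi'(s)\|$. It suffices to show that $K\le\theta$. Suppose not. Let the maximum be attained at $s_0$, and put $R=(2r-|s_0|)/2$. Then $\|\xi'(s_0)\|=K/(2R)$, and $\|\xi'\|\le K/R$ on $|s-s_0|\le R$.

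On the smaller disc of radius $R'=\theta R/K$ about $s_0$, the map stays within $\theta$ of $\xi(s_0)$. Let $y$ be its expression in the affine chart centered at $\xi(s_0)$. Then $\|y'\|^2\le\|\xi'\|^2/\cos^4\theta\le2\|\xi'\|^2$, and $\|y'(s_0)\|=\|\xi'(s_0)\|$. As $\|y'\|^2$ is subharmonic,
\[
\pi\theta^2/4=\pi R'^2\|y'(s_0)\|^2\le2\int\|\xi'\|^2,
\]
which contradicts the hypothesis.
\end{proof}

We use the coordinate $w=\log t\in\C/2\pi\mathrm i\mathbb Z$, and we denote by $\mathrm{vol}$ the pullback to $\Gamma$ of the area measure in $w$. For $0<r\le1$, call $P\in\Gamma^\circ$ \emph{$r$-good} if two conditions hold. First, the branch through $P$ extends within $\Gamma^\circ$ over the disc $|w-w(P)|\le2r$. Second, the area of $\z$ over this disc is less than $\pi\theta^2/8$.

\begin{lemma}\label{l:good}
The set of points that are not $r$-good has volume $\Oh(\Dn Br^2)$.
\end{lemma}

\begin{proof}
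Suppose that the branch through $P$ does not extend. Then some radius of the largest open disc on which it does extend lifts to a path from $P$ to a point $Q\in S$. Thus $P$ is the end of a lift, starting at $Q$ and otherwise contained in $\Gamma^\circ$, of a segment of length at most $2r$. Each segment has at most $\nu_Q$ such lifts. These points $P$ therefore have total volume at most $4\pi r^2\sum_Q\nu_Q$, and Lemma~\ref{l:ram} applies.

Now consider the points $P$ whose branch does extend. If the lifted disc about $P$ contains a given point $P'$, then $P$ is recovered from $w(P)$ by lifting a segment from $P'$. So these $P$ have volume at most $4\pi r^2$. By Fubini's theorem, the integral over $P$ of the area of $\z$ over the disc is at most $4\pi r^2\cdot\pi\delta$. By Markov's inequality, the second condition fails on a set of volume $\Oh(r^2\delta/\theta^2)=\Oh(r^2D\delta)$. Finally, $D\delta\le\Dn B$ by~\eqref{e:delta}.
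\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:branch}]
Put $v=\log\frac\tau{1-\tau}=\mathrm{Re}\,w$, and let $P_v\in\Gamma^\circ$ be the point of the lifting with parameter $v$. The phase and the sheet are uniform. Hence, for measurable $F\ge0$,
\begin{equation}\label{e:avg}
\E\int F(P_v)\,dv=\frac1{2\pi\Dn}\int_\Gamma F\,d\mathrm{vol}.
\end{equation}

If $|\tau'-\tau|\le r\tau(1-\tau)/4$, the corresponding values of~\eqref{e:t} satisfy
\[
\Big|\frac{t'}t-1\Big|=\frac{|\tau'-\tau|}{\tau|1-\tau'|}\le\frac r3,
\]
and so $|w'-w|\le r$. By Lemma~\ref{l:heinz}, $\rho(\tau)\ge r\tau(1-\tau)/4$ whenever $P_v$ is $r$-good.

Put $Y(v)=\tau(1-\tau)/(4\rho(\tau))$, so that $X_\Lambda=4\int_{-\Lambda}^\Lambda Y\,dv$. Let $\ell(\lambda)$ be the expected length of $\{v:|v|\le\Lambda,\ Y(v)>\lambda\}$. Clearly $\ell(\lambda)\le2\Lambda$. For $\lambda\ge1$, Lemma~\ref{l:good} and~\eqref{e:avg} give $\ell(\lambda)=\Oh(B/\lambda^2)$. Splitting at $\lambda=\max\{1,\sqrt{B/\Lambda}\}$, we get
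\[
\E\int_{-\Lambda}^\Lambda Y^{3/2}\,dv=\frac32\int_0^\infty\lambda^{1/2}\ell(\lambda)\,d\lambda=\Oh\big(\Lambda+\Lambda^{1/4}B^{3/4}\big).
\]
By H\"older's inequality, $X_\Lambda^{3/2}\le8(2\Lambda)^{1/2}\int_{-\Lambda}^\Lambda Y^{3/2}\,dv$. The theorem follows.
\end{proof}

\section{Analysis of \BH}

For equal degrees and $I=\{1,\dots,n\}$ we have $B=n^2$. For very unequal degrees $B$ can be much larger, so we introduce the equations in blocks of comparable degree. In this section, $\tO$ hides a factor $\log^{\Oh(1)}(N/\e)$.

\subsection{The Algorithm}

Let $I_1,\dots,I_J$ be the nonempty sets $\{i:2^k\le d_i<2^{k+1}\}$, in order of increasing $k$. Then $J\le\min(n,\log_2D)$. Put $\s=\e/(100\sqrt N)$, and let $M$ be the least power of two with $M\ge(100N/\s)^4$.

For a unit vector $z$, every form of degree $d$ has an orthogonal decomposition
\begin{equation}\label{e:dec}
c\,\langle X,z\rangle^d+\sqrt d\,\langle X,z\rangle^{d-1}\lambda+r.
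\end{equation}
Here $c\in\C$, $\lambda$ is a linear form vanishing at $z$, and $r$ lies in the space $R_z$ of forms vanishing at $z$ together with their derivative. The squared norm is $|c|^2+\|\lambda\|^2+\|r\|^2$; see~\cite[Lemma~8.1]{BC}. Let $\Pi_z$ be the orthogonal projection onto $R_z$.

Algorithm \BH\ (Block Homotopy) numerically simulates the following process. Draw $\tilde f\sim N(f,\s^2\Id)$ and standard Gaussian linear forms $\ell_1,\dots,\ell_n$. Let $F=(\ell_1,\dots,\ell_n)$, and let $\z$ be its zero. Then, for $j=1,\dots,J$, do the following.
\begin{enumerate}
\item Multiply a unit representative of $\z$ by a fresh uniform phase, obtaining $z$. For $i\in I_j$, draw a standard Gaussian form $v_i$ of degree $d_i$ and put
\[
g_i=\sqrt{d_i}\,\langle X,z\rangle^{d_i-1}\ell_i+\Pi_zv_i.
\]
\item Let $G$ be $F$ with $\ell_i$ replaced by $g_i$ for $i\in I_j$. Then update $F$ by replacing these $\ell_i$ by $\tilde f_i$.
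\item Replace $\z$ by the end of the lifting of the segment from $G$ to $F$ that starts at $\z$.
\end{enumerate}
At the end, $F=\tilde f$.

\subsection{Induced Probability Distributions}

\begin{lemma}\label{l:dist}
Conditionally on $\tilde f$, the following holds at each stage $j$. The forms $g_i$, $i\in I_j$, and the remaining forms $\ell_i$ are independent standard Gaussians. Given these forms, the lifting starts at a random zero of $G$, exists on $[0,1]$ almost surely, and ends at a random zero of $F$.
\end{lemma}

\begin{proof}
We use induction on $j$. Let $V\subseteq\proj^n$ be the zero set of the $\tilde f_i$ in the earlier blocks, and let $k$ be the number of the other equations. Almost surely $V$ is a smooth complete intersection of dimension $k$.

Let $u$ be a standard Gaussian system of $k$ equations of arbitrary degrees $e_i$. The Kac--Rice formula~\cite[Ch.~6]{AW} states that, for measurable $\Phi\ge0$,
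\[
\E\sum_{\xi\in V,\ u(\xi)=0}\Phi(u,\xi)=(2\pi)^{-k}\int_V\E\Big(\big|\det\De u(\xi)|_{T_\xi V}\big|^2\,\Phi(u,\xi)\ \Big|\ u(\xi)=0\Big)\,d\xi.
\]
The number of terms in the sum is almost surely constant. Choose one of the zeros $\xi$ uniformly, choose a uniform unit representative $z$ of it, and decompose each $u_i$ as in~\eqref{e:dec}. Then $c=0$ and $\De u(z)=\mathrm{diag}(\sqrt{e_i})\,\lambda$. So $(z,\lambda,r)$ has density proportional to
\[
\big|\det\lambda|_{T_\xi V}\big|^2\,e^{-\|\lambda\|^2/2}\,e^{-\|r\|^2/2}.
\]
Consequently the law of $(z,\lambda)$ does not depend on the degrees $e_i$. Given $(z,\lambda)$, each $r_i$ is an independent standard Gaussian in $R_z$.

By the induction hypothesis, $z$ and the forms $\ell_i$ present at the beginning of stage $j$ have this law, with all $e_i=1$. Step~(1) converts it into the law with $e_i=d_i$ for $i\in I_j$. This proves the assertions about $G$.

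The law of $G$ is invariant under multiplying the $g_i$ by a common phase, and $F,G\notin\Sigma$ almost surely. As in Section~\ref{s:branch}, the segment then avoids $\Sigma$ almost surely. So the liftings give a bijection between the zeros of $G$ and those of $F$.
\end{proof}

\begin{lemma}\label{l:sup}
Let $f,g$ be random systems whose segment almost surely avoids $\Sigma$, and let $\z_0$ be a random zero of $g$, given $(f,g)$. Suppose that for each $\tau\in[\tau_0,1]$ the equations of $q_\tau$ are independent isotropic Gaussians of variance at least $\s^2$. Then, for $R\ge1$ and $M\ge2$,
\[
\Prob\Big\{\|f\|,\|g\|\le R\ \text{ and }\ \max_{\tau_0\le\tau\le1}\kappa(q_\tau,\z_\tau)\ge M\Big\}\le\frac{256\,n^2D^2R^2}{\s^4M^2}.
\]
\end{lemma}

\begin{proof}
Assume $\|f\|,\|g\|\le R$, and write $\kappa=\kappa(q_\tau,\z_\tau)$. Choose unit representatives $z_\tau$ with $\dot z_\tau\perp z_\tau$. Then $\|\dot z_\tau\|\le2R\kappa$, and by~\eqref{e:der},
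\[
\Big\|\frac d{d\tau}A(q_\tau,z_\tau)\Big\|\le6DR+(3D^2R+1)\,2R\kappa\le14D^2R^2\kappa.
\]
Since $1/\kappa$ is the least singular value of $A(q_\tau,z_\tau)$, the function $\kappa^{-2}$ is Lipschitz with constant $28D^2R^2$.

Take an equally spaced grid in $[\tau_0,1]$ with at most $32D^2R^2M^2$ points and mesh at most $(28D^2R^2M^2)^{-1}$. If $\kappa\ge M$ somewhere, then $\kappa\ge M/\sqrt2$ at a grid point. At each grid point $\z_\tau$ is a random zero of $q_\tau$. By~\eqref{e:tail}, this event has probability at most $8n^2(\s M)^{-4}$ there. Summing over the grid gives the bound.
\end{proof}

\subsection{The Cost of an Iteration}\label{ss:pack}

Let $N_i=\binom{n+d_i}n$. The gradient of a form of degree $d_i$ is the product of a matrix $C_i$ with the vector of monomials of degree $d_i-1$. This matrix has $n+1$ rows and $s_i=N_id_i/(n+d_i)$ columns.

Once the powers of the variables are known, each monomial costs at most $\min(n+1,D)=\Oh(\log N)$ multiplications. Also $(n+1)s_i\le N_i\min(n+1,D)$. By Theorem~\ref{t:ATH} and~\eqref{e:N}, an iteration of \ATH\ therefore costs $\tO(N+n^3)=\tO(N)$. The following lemma lets us do better.

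\begin{lemma}\label{l:pack}
Let $C$ be an $r\times s$ matrix whose entries are integers of at most $b$ bits. After a preprocessing of cost $\Oh(rs+b)$, the product of $C$ with any vector $v$ of such integers can be computed at cost $\Oh(s+r(b+\log s))$.
\end{lemma}

\begin{proof}
Let $W=2^\beta$ with $\beta=2b+\lceil\log_2s\rceil+2$. Store the $k$th column as the single number $c_k=\sum_{i=0}^{r-1}C_{ik}W^i$. The digits in base $W$ of
\[
\sum_kv_kc_k+\frac W2\sum_{i=0}^{r-1}W^i
\]
are the numbers $(Cv)_i+W/2$. To read them, divide by $W^r$ and extract $r\beta$ binary digits by doubling, comparing and subtracting.
\end{proof}

\begin{proposition}\label{p:cost}
After a preprocessing of cost $\tO(N)$ per stage, an iteration of \ATH\ within \BH\ costs $\tO(N/n)$.
\end{proposition}

\begin{proof}
If $n\le D$, then $n\le\log_2N$ and there is nothing to prove. So assume $D<n$, which gives $D\le\log_2N$.

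The coefficients of $F$ and $G$ in the monomial basis have modulus at most $M\sqrt{D!}$, and monomials have norm at most $1$. By Theorem~\ref{t:ATH} we may round these coefficients to $\tO(1)$ bits. We then preprocess the real and imaginary parts of the scaled matrices $C_i$ as in Lemma~\ref{l:pack}.

The monomials in $y(s)$, truncated at order $p$, have dyadic coefficients with $\tO(1)$ bits. So the $i$th gradient costs $\tO(s_i+n)$. As $s_i\le N_iD/n$, the whole Jacobian costs $\tO(N/n+n^2)$.

The matrices $A$ of the linear systems satisfy $\|A\|,\|A^{-1}\|\le M^2$. Round $A$ to $b=\tO(1)$ bits. Start from $Y=A^*/M^4$ and iterate $Y\mapsto2Y-YAY$, rounding to $b$ bits each time. Initially $\|\Id-YA\|\le1-M^{-8}$. Each iteration squares $\Id-YA$, up to an error of norm at most $M^32^{-b}$. After $\Oh(\log M+\log b)$ iterations, $Y$ is within $M^{\Oh(1)}2^{-b}$ of $A^{-1}$. By Lemma~\ref{l:pack}, each matrix product costs $\tO(n^2)$. Finally, $n^2\le2N/n$.
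\end{proof}

\subsection{Worst-case Analysis (proof)}

\begin{proof}[Proof of Theorem~\ref{t:worst}]
By Lemma~\ref{l:dist}, the final $\z$ is a random zero of $\tilde f$. We discard four events.

First, $\|\tilde f-f\|>\e$ has probability at most $2N\s^2/\e^2<10^{-3}$.

Second, let $R=100\sqrt N$. The sum of the squared norms of all the $\tilde f_i,\ell_i,v_i,g_i$ has expectation at most $9N$. So it exceeds $R^2$ with probability less than $10^{-3}$.

Third, along every segment each equation has variance at least $\s^2/2$. By Lemmas~\ref{l:dist} and~\ref{l:sup}, the probability that the norms are at most $R$ but some lifting is not $M$-regular is at most $1024\,n^3D^2R^2\s^{-4}M^{-2}<10^{-3}$.

Fourth, consider the stage whose block has degrees in $[2^k,2^{k+1})$. All equations present have degree less than $2^{k+1}$, so $B\le2n^2$. Apply Theorem~\ref{t:branch} conditionally on $\tilde f$, on the remaining $\ell_i$, and on the $g_i$ up to a common phase. It shows that~\eqref{e:K} has expectation $\Oh(n\log M)$. By Markov's inequality, the sum of~\eqref{e:K} over the stages is $\Oh(Jn\log M)=\tO(n)$, except with probability $10^{-2}$.

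It remains to simulate the process outside these events. A Gaussian or a uniform phase can be realized as a function of an infinite sequence of coin tosses. By the Box--Muller formulas, it can be computed to within $2^{-b}$ at cost $b^{\Oh(1)}$, except with probability $2^{-b}$. We thus obtain $\tilde f$, the $\ell_i$, the $v_i$ and the phases to within $M^{-30p}$, at cost $\tO(N)$ and with failure probability less than $10^{-3}$.

At the beginning of each stage we compute $\z$ to within $M^{-25p}$. In the first stage this is done by Gaussian elimination. Here Lemma~\ref{l:pert}(3) applies, because $\De G(z)$ is the matrix of the $\ell_i$ with rows scaled by factors in $[1,\sqrt D]$, and so the linear system has $\kappa\le\sqrt D\,M$. In later stages we prolong the last corrector of the preceding stage. That corrector involves only the system $F$, so errors do not accumulate from stage to stage. The representative in step~(1) is taken to be the one nearest to the computed vector. This choice does not affect the distributions, since the phase is fresh.

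Next,
\[
g_i=v_i+\langle X,z\rangle^{d_i-1}\Big(\sqrt{d_i}\,\ell_i-\De v_i(z)X+(d_i-1)v_i(z)\langle X,z\rangle\Big).
\]
The Bombieri--Weyl norm is submultiplicative, so this expression is Lipschitz in $(z,v_i,\ell_i)$ with constant $\Oh(D^3R)$. Each of its coefficients is a sum of $\Oh(\log N)$ easily computed terms. Hence $G$ is obtained to within $M^{-20p}$ at cost $\tO(N)$.

Theorem~\ref{t:ATH} now applies to every stage. By Proposition~\ref{p:cost}, the total cost is $\tO(N)+\tO(n)\cdot\tO(N/n)=\tO(N)$. The normalized output is within $2\eta\le\e$ of $\z$. To bound the cost in all cases, we stop with an arbitrary unit vector if this number of operations is exceeded or if an operation is undefined.
\end{proof}

\section{A Quasi-linear Solution to Smale's 17th Problem}

\subsection{Certification}

Let $f\in S(\Hd)$ and $M\ge100\max(n,D)$. We say that a unit vector $x$ \emph{passes the $M$-test} for $f$ if
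\[
\|f(x)\|\le M^{-6}\quad\text{and}\quad\|A(f,x)^{-1}\|_F\le M.
\]
The test costs $\Oh(N\log N)$. If $x$ passes, Lemma~\ref{l:pert}(3) provides a zero $\z$ within $2M^{-5}$ of $x$ with $\mun(f,\z)\le2\sqrt D\,M$. By~\eqref{e:gamma}, $x$ is then an approximate zero of $f$.

Put $m(f)=100\max(n,D)\,\mu_2(f)$.

\begin{lemma}\label{l:test}
Let $f_0\in S(\Hd)\setminus\Sigma$, $M\ge m(f_0)^2$ and $\e=M^{-8}$. Run \BH\ with accuracy $\e$ on a system $f_1\in S(\Hd)$ with $\|f_1-f_0\|\le\e$. With probability at least $1/2$, the output passes the $M$-test for every $f\in S(\Hd)$ with $\|f-f_0\|\le\e$.
\end{lemma}

\begin{proof}
Write $m=m(f_0)$. At least three quarters of the zeros of $f_0$ have $\mun\le2\mu_2(f_0)$. Call them good. Lemma~\ref{l:pert} applies at each good zero with $m$ in place of $M$. In particular, good zeros are more than $\arctan m^{-4}$ apart.

If $\|\tilde f-f_0\|\le2\e$, then $\tilde f$ has a zero within $4m\e$ of each good zero, and these zeros are distinct. By Theorem~\ref{t:worst}, with probability at least $\frac34-\frac14$ the output $x$ is within $5m\e\le M^{-7}$ of a good zero. In that case $\|f(x)\|\le3DM^{-7}+\e\le M^{-6}$. Also $\|A(f,x)^{-1}\|_F\le2m\sqrt{n+1}\le M$ by Lemma~\ref{l:pert}(1).
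\end{proof}

Let $k_0=\lceil\log_2(100N)\rceil$.

\subsection{Condition-based Analysis (proof)}

\begin{proof}[Proof of Corollary~\ref{c:cond}]
Normalize $f$. For $k=k_0,k_0+1,\dots$, run \BH\ with $\e=2^{-8k}$, and stop when the output passes the $2^k$-test. Round $k$ costs $Nk^{\Oh(1)}$. By Lemma~\ref{l:test}, each round with $2^k\ge m(f)^2$ succeeds with probability at least $1/2$, independently of the others. Summing over $k$ gives the bound.
\end{proof}

\subsection{Average and Smoothed Analysis (proof)}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $a_0$ and $a_1$ be the coefficients of $X_0^{d_1}$ and $X_1^{d_1}$ in the first equation of $f$. Almost surely $a_0\ne0$. The algorithm works with $f/a_0$, so it is invariant under scaling. Let $u=\mathrm{Re}(a_1/a_0)$, which is one of the real coordinates of $f/a_0$.

For $k=k_0,k_0+1,\dots$ we perform the following round, skipping it if $|u|>2^k$. Put $\e=2^{-8k}$. Let $f^{(k)}$ be obtained from $f/a_0$ by replacing $u$ with $\e\lfloor u/\e\rfloor$ and then normalizing. Run \BH\ $3k$ times on $(f^{(k)},\e)$. As coin tosses use disjoint blocks, of fixed length, of the binary digits of $u/\e-\lfloor u/\e\rfloor$. Stop if one of the outputs passes the $2^k$-test for the normalization of $f/a_0$.

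Any output is an approximate zero of $f$. Each digit costs $\Oh(1)$, so round $k$ costs $Nk^{\Oh(1)}$. We bound the probability that it fails when $f\sim N(\bar f,\s^2\Id)$.

First, since $\E|a_1|^2\le3$ and $a_0$ has density at most $1/(2\pi\s^2)$,
\[
\Prob\{|u|>2^k\}\le\Prob\{|a_1|>2^{k/2}\}+\Prob\{|a_0|<2^{-k/2}\}\le4\s^{-2}2^{-k}.
\]

Second, Proposition~\ref{p:BC} and the Cauchy--Schwarz inequality give $\E\mu_2(f)\le3N/\s$. Hence
\[
\Prob\{m(f)^2>2^k\}\le300N^2\s^{-1}2^{-k/2}.
\]

Third, fix $a_0$ and all real coordinates of $f/a_0$ other than $u$. Divide $[-2^k,2^k)$ into the intervals of length $\e$ on which $f^{(k)}$ is constant. Since $\|f/a_0\|\ge1$, the normalized systems belonging to one interval are within $\e$ of each other.

Suppose that an interval contains a system $f_0$ with $m(f_0)^2\le2^k$. For $u$ uniform in this interval, the digits are independent fair coins. By Lemma~\ref{l:test}, the round fails on at most a fraction $2^{-3k}$ of the interval. So the values $u\in[-2^k,2^k)$ for which $m(f)^2\le2^k$ and the round fails have Lebesgue measure at most $2^{1-2k}$. The conditional law of $u$ is Gaussian with standard deviation $\s/|a_0|$, and $\E|a_0|\le2$. This event therefore has probability at most $4\s^{-1}2^{-2k}$.

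Altogether, round $k$ fails with probability $\Oh(N^2\s^{-2}2^{-k/2})$. The expected cost is at most
\[
\sum_{k\ge k_0}Nk^{\Oh(1)}\min\big\{1,\ \Oh(N^2\s^{-2}2^{-k/2})\big\}=\Oh\big(N\log^c(N/\s)\big).
\]
For the last assertion take $\bar f=0$ and $\s=1$, and use the invariance under scaling.
\end{proof}

\section{Homotopies with a Fixed Start System}

We finally prove Theorem~\ref{t:total}. By~\cite[Lemma~10.5]{BC}, $\mu_{\max}^2(\oU)\le2(n+1)^D$. Put $M_0=100nD(n+1)^D$. By Lemma~\ref{l:pert}(3),
\begin{equation}\label{e:start}
\begin{gathered}
\text{if $\|q-\oU\|\le M_0^{-6}$, then each zero of $\oU$ continues to}\\
\text{a zero $\z$ of $q$ within distance $2M_0^{-5}$, and $\kappa(q,\z)\le2M_0$.}
\end{gathered}
\end{equation}
We use the notation of Section~\ref{s:branch}, with $g=\oU$ and $I=\{1,\dots,n\}$. Here $B\le n^2D/2$.

\subsection{Arbitrary Inputs}

There is no Gaussian noise now. We control the condition number by a length--area estimate instead.

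\begin{lemma}\label{l:la}
Let $\Phi$ be a meromorphic function on $\Gamma$ with at most $k\Dn$ poles, counted with multiplicity. Let $h_0\in\mathbb R$ and $H>0$. The probability that $\log|\Phi(P_v)|$ takes both values $h_0$ and $h_0+H$ on $|v|\le\Lambda$ is at most $2\Lambda k/H$.
\end{lemma}

\begin{proof}
Let $F$ equal $|d\log\Phi/dw|^2$ where $h_0\le\log|\Phi|\le h_0+H$, and $0$ elsewhere. On the components where it is nonconstant, $\Phi$ takes each value at most $k\Dn$ times. So $\int_\Gamma F\,d\mathrm{vol}\le2\pi Hk\Dn$, and~\eqref{e:avg} gives $\E\int F(P_v)\,dv\le kH$. If both values are taken, then $\int F(P_v)\,dv\ge H^2/(2\Lambda)$ by the Cauchy--Schwarz inequality. Now apply Markov's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:total}(1)]
Put $\tau_1=1-\e/4$, $\Lambda=\log(4M_0^6/\e)$ and $H=40n^2D\Lambda$. The part $v\le-\Lambda$ of the lifting is covered by~\eqref{e:start}, and $\tau\le\tau_1$ implies $v\le\Lambda$.

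Consider the $n$ functions $X_i/X_0$ on $\Gamma$, and the function $\Delta$ of~\eqref{e:Delta} with $u=X_0$. They are well defined, because every component of $\Gamma$ contains a point over $t=0$, where $X_0\ne0$. Together they have at most $n\delta+2\Dn B\le2n^2D\Dn$ poles. At $v=-\Lambda$, by~\eqref{e:start} and~\eqref{e:absDelta}, we have $|X_i/X_0|\le2$ and $|\Delta|\ge(2M_0)^{-n}\ge e^{-n\Lambda}$.

By Lemma~\ref{l:la}, with probability at least $9/10$ we have, for all $|v|\le\Lambda$ and all $i$,
\[
|X_i/X_0|\le2e^H,\qquad|\Delta|\ge e^{-n\Lambda-H}.
\]
Then~\eqref{e:absDelta} gives $|\det\De g_t(\z)|_{\z^\perp}|\ge e^{-\Oh(nDH)}$. Since $\|\De g_t(\z)\|\le3D(1+e^\Lambda)$, we get $\log\kappa(g_t,\z)=\Oh(nDH)$. As $q_\tau=(1-\tau)e^{\mathrm i\varphi}g_t$, the lifting is $M$-regular on $[0,\tau_1]$ for an explicit $M$ with $\log M=\Oh(n^3D^2\Lambda)$.

By Theorem~\ref{t:branch} and Markov's inequality, \eqref{e:K} is $\Oh(n\sqrt D\log M)$ with probability at least $9/10$. The program evaluates $\De f$ on truncated series at cost $\Oh(nLp^2)$ by forward differentiation. The phase and the starting zero are sampled to the required accuracy at cost $(nD\log M)^{\Oh(1)}$, with failure probability at most $1/10$. We stop the computation if it exceeds the resulting bound on its cost.

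Finally, $q_{\tau_1}(\z_{\tau_1})=0$ implies $\|f(\z_{\tau_1})\|\le(1-\tau_1)/\tau_1\le\e/2$. So the normalized output has residual at most $\e$.
\end{proof}

\subsection{Gaussian Inputs}

\begin{proof}[Proof of Theorem~\ref{t:total}(2)]
The diagonal unitary maps that fix $\oU$ permute its zeros transitively. The law of $f$ is invariant under these maps and under multiplication by a phase, and so are $\kappa$ and $\rho$. As in~\cite[Prop.~10.4]{BC}, we may therefore analyze the lifting as if it started at a random zero of $e^{\mathrm i\varphi}\oU$.

Let $M\ge(NM_0)^{30}$, $R=M^{1/10}$ and $\tau_0=M_0^{-6}/(2R)$. If $\|f\|\le R$, the interval $[0,\tau_0]$ is covered by~\eqref{e:start}. On $[\tau_0,1]$, Lemma~\ref{l:sup} applies with $\s=\tau_0$, conditionally on $\varphi$. The probability that the lifting is not $M$-regular on $[0,1]$ is thus at most
\[
\frac{2N}{R^2}+\frac{256\,n^2D^2R^2}{\tau_0^4M^2}\le M^{-1/10}.
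\]

Let $M_*$ be the least power of two with $M_*\ge(NM_0)^{30}$, and put $M^{(j)}=M_*^{2^j}$ for $j\ge0$. Run number $j$ consists of \ATH\ with parameter $M^{(j)}$, followed by the $(M^{(j)})^4$-test for $f/\|f\|$. If the lifting is $M^{(j)}$-regular, the test is passed, by Theorem~\ref{t:ATH} and Lemma~\ref{l:pert}(1). Let $T_j$ be the cost of the run in that case, and put $T_j=0$ otherwise. By Theorem~\ref{t:branch} and~\eqref{e:K}, $\E T_j^{3/2}\le(2^jN)^{\Oh(1)}$.

In round $k=1,2,\dots$ the algorithm grants $2^k$ operations to each of the runs $0,\dots,k$. It stops as soon as a test is passed. Let $j_*$ be the first index for which the lifting is regular. The total cost is $\Oh\big((T_{j_*}+2^{j_*})^{5/4}\big)$. For $j\ge1$ we have $\Prob\{j_*\ge j\}\le(M^{(j-1)})^{-1/10}$, which decays doubly exponentially in $j$. By H\"older's inequality, the average cost is at most
\[
\sum_{j\ge0}(2^jN)^{\Oh(1)}\Prob\{j_*\ge j\}^{1/6}=N^{\Oh(1)}.\qedhere
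\]
\end{proof}

{\small
\begin{thebibliography}{99}

\bibitem{ABBCS} D.~Armentano, C.~Beltr\'an, P.~B\"urgisser, F.~Cucker, and M.~Shub. Condition length and complexity for the solution of polynomial systems. \emph{Found. Comput. Math.} 16, 2016.

\bibitem{AW} J.-M.~Aza\"is and M.~Wschebor. \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem{BP} C.~Beltr\'an and L.~M.~Pardo. Fast linear homotopy to find approximate zeros of polynomial systems. \emph{Found. Comput. Math.} 11, 2011.

\bibitem{BS} C.~Beltr\'an and M.~Shub. Complexity of Bezout's theorem VII: distance estimates in the condition metric. \emph{Found. Comput. Math.} 9, 2009.

\bibitem{BC} P.~B\"urgisser and F.~Cucker. On a problem posed by Steve Smale. \emph{Ann. of Math.} 174, 2011. arXiv:0909.2114.

\bibitem{BCL} P.~B\"urgisser, F.~Cucker, and P.~Lairez. Rigid continuation paths II. Structured polynomial systems. \emph{Forum Math. Pi} 11, 2023.

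\bibitem{HSW} J.~D.~Hauenstein, A.~J.~Sommese, and C.~W.~Wampler. Regeneration homotopies for solving systems of polynomials. \emph{Math. Comp.} 80, 2011.

\bibitem{vdH} J.~van der Hoeven. Reliable homotopy continuation. Preprint.

\bibitem{KMS} M.-H.~Kim, M.~Martens, and S.~Sutherland. Geometry of polynomials and root-finding via path-lifting. \emph{Nonlinearity} 31, 2018.

\bibitem{L1} P.~Lairez. A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time. \emph{Found. Comput. Math.} 17, 2017.

\bibitem{L2} P.~Lairez. Rigid continuation paths I. Quasilinear average complexity for solving polynomial systems. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem{MS} A.~Morgan and A.~Sommese. A homotopy for solving general polynomial systems that respects $m$-homogeneous structures. \emph{Appl. Math. Comput.} 24, 1987.

\bibitem{Pan} V.~Pan. \emph{How to Multiply Matrices Faster}. Lecture Notes in Comput. Sci. 179, Springer, 1984.

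\bibitem{SS1} M.~Shub and S.~Smale. Computational complexity: on the geometry of polynomials and a theory of cost I. \emph{Ann. Sci. \'Ecole Norm. Sup.} 18, 1985.

\bibitem{SS5} M.~Shub and S.~Smale. Complexity of Bezout's theorem V: polynomial time. \emph{Theoret. Comput. Sci.} 133, 1994.

\bibitem{Sm} S.~Smale. Mathematical problems for the next century. In \emph{Mathematics: Frontiers and Perspectives}. Amer. Math. Soc., 2000.

\bibitem{TVV} S.~Telen, M.~Van Barel, and J.~Verschelde. A robust numerical path tracking algorithm for polynomial homotopy continuation. arXiv:1909.04984.

\bibitem{Ti} S.~Timme. Mixed precision path tracking for polynomial homotopy continuation. arXiv:1902.02968.

\end{thebibliography}
}

\end{document}
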